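# Dynamic Submodular Maximization Against an Adaptive Adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of maintaining a good solution for a monotone submodular function while elements are inserted and deleted. The known fast algorithms for this problem assume an oblivious adversary, whose updates do not depend on the solutions it has been shown. We remove this assumption. For a cardinality constraint $k$, we maintain a $(1/2-\varepsilon)$-approximation with a polylogarithmic worst-case number of queries per update, against an adversary that sees the algorithm's entire memory. The ratio is optimal even for oblivious adversaries. For a matroid of rank $k$, we maintain a $(1/4-\varepsilon)$-approximation with $\tilde O(k)$ queries per update. Both algorithms share features with the iterative pruning method that Balkanski, Garimidi, Gkatzelis, Schoepflin and Tan introduced for clock auctions. We also show that randomization is necessary: for every fixed $k$, a deterministic algorithm with subpolynomial amortized query complexity cannot beat the trivial ratio $1/k$.

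## 1 Introduction

In 2020, Lattanzi et al. [16] and Monemizadeh [19] initiated the study of fully dynamic submodular maximization. A ground set undergoes $n$ insertions and deletions. After each update, an algorithm must output at most $k$ of the current elements so as to approximately maximize a monotone submodular function, using few queries to that function. Recomputing a solution takes a linear number of queries. In contrast, a $(1/2-\varepsilon)$-approximation can be maintained with polylogarithmically many amortized queries [16, 4].

Much has been learned since then. Chen and Peng [13] proved that, for every constant $\varepsilon>0$ and sufficiently large $k$, ratio $1/2+\varepsilon$ requires $n^{\tilde\Omega(\varepsilon)}/k^3$ amortized queries. For matroids of rank $k$, ratio $1/4-\varepsilon$ was obtained with $\tilde O(k^2)$ queries per update [14], with $\tilde O(k)$ queries [5], and very recently with polylogarithmically many expected amortized queries [6].

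These algorithms share a restriction: the update sequence must be independent of their random choices. They draw the solution at random from large pools of useful elements and discard whatever the drawn elements make redundant. An oblivious adversary has to delete much of a pool before it damages the solution, and these deletions pay for the repair. An *adaptive* adversary can simply delete the solution. This also happens without any malice, for instance when recommended items sell out or selected workers become unavailable.

This raises two questions. Can a constant approximation be maintained efficiently against an adaptive adversary? Can it be maintained deterministically? To our knowledge, both were open even for a cardinality constraint and with $\mathrm{poly}(k,\log n)$ queries per update.

### 1.1 Our Results

The answer to the first question is yes, with the optimal ratio. The answer to the second is no.

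- **Cardinality constraints (Section 3).** We maintain a $(1/2-\varepsilon)$-approximation against an adaptive adversary with $O(\varepsilon^{-5}\log^4(n/\varepsilon)\log^3k)$ queries per update. By [13], the constant $1/2$ cannot be improved. Our query bound holds for every update, whereas the earlier polylogarithmic bounds are amortized.
- **Matroid constraints (Section 4).** We maintain a $(1/4-\varepsilon)$-approximation against an adaptive adversary with $k\cdot\mathrm{poly}(\log n,1/\varepsilon)$ queries per update. This matches the ratio of [14, 5, 6], though not the query bound of [6].
- **Deterministic algorithms (Section 5).** For every fixed $k$ and $\eta>0$, a ratio above $(1+\eta)/k$ requires $n^{\Omega(1)}$ amortized queries. The best single element already gives ratio $1/k$.

**Iterative pruning.** Our method shares features with the budget-feasible auctions of Balkanski et al. [3], who needed to dispense with a random sample of bidders. They proceed in phases whose scale doubles. In each phase, bidders receive offers tied to their marginal contributions and to a target value. Those who refuse are eliminated, those who accept are set aside, and the phase stops once the target is met.

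We use a similar process to dispense with the secret sample of a dynamic algorithm. In ours the target is fixed, and the quantity that doubles is the *share* of the target that one element may supply. If the share is $1/m$, then at most $m$ elements are set aside for the next phase, and each deletion destroys at most a $1/m$ fraction of the target. A phase therefore costs about $m$ queries and stays useful for about $m$ updates, up to polylogarithmic factors, *whichever* elements are deleted. The result is a fractional solution that needs no secrecy, and we round it afresh after every update.

**Estimating marginal contributions.** The marginal contribution of an element to a random set can be large with small probability, so a direct estimate of its mean would take about $k$ samples. We estimate a capped mean instead. Lemma 4 shows that the part above the cap is negligible for any set of elements tested against a common fractional solution. We lower the acceptance threshold in passes, like a descending clock, so that only polylogarithmically many such sets arise.

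### 1.2 Related Work

**Dynamic and streaming algorithms.** Hierarchies that are rebuilt at geometrically spaced intervals appear in [16, 14]. Spreading the rebuilding over time is a classical technique [20]. The threshold $\mathrm{OPT}/2k$ and the parallel guesses of the optimum are from Badanidiyuru et al. [2], and Alaluf et al. [1] apply such thresholds to fractional solutions. Section 4 uses the swapping rule of Chakrabarti and Kale [12]. It also follows Barbosa et al. [7] in accounting for elements that most runs of an algorithm would ignore. A separate line of work bounds the number of changes to the solution [15].

**Adaptive deletions.** Deletion-robust summaries [17, 18] tolerate $d$ arbitrary deletions. They may test each element against $\Omega(d)$ partial solutions, so rebuilding them every $d$ updates gives no saving. The general reduction of Beimel et al. [9] concerns numerical estimates and has polynomial overhead. In dynamic graph algorithms, adaptivity has been handled by rounding fractional solutions with fresh coins [21] and by keeping fractional solutions well spread [10]. We use both principles.

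**Lower bounds.** Bateni et al. [8] proved lower bounds for deterministic dynamic $k$-center by revealing a graph metric gradually. Section 5 uses their adversary. The new step is to turn an arbitrary metric into a submodular function.

## 2 Preliminaries

Let $f$ be a monotone submodular function on a finite universe, with $f(\emptyset)=0$. We write $f(T\mid S)=f(S\cup T)-f(S)$ and omit braces around single elements. We use three standard facts:

- $f(T\mid S)$ is non-increasing in $S$;
- $f(T\mid S)\le\sum_{e\in T}f(e\mid S)$;
- $\min\{f,c\}$ is monotone submodular for every $c\ge0$.

There are at most $n$ updates, where $n$ is known and $2\le k\le n$. The set of *live* elements after update $s$ is $V_s$, and $V_s=\emptyset$ for $s\le0$. An element that is inserted again is treated as a new copy. After update $s$ the algorithm outputs a feasible subset of $V_s$, and $\mathrm{OPT}_s$ is the largest value of such a subset. As in [13], cost is measured in oracle queries. For matroids we count both value and independence queries. All other computation in our algorithms is polynomial.

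The function $f$ is fixed in advance. The *adaptive adversary* knows $f$, and it chooses each update after seeing the algorithm's memory and all coins tossed so far. Our bounds do not depend on the size of the universe.

**Lemma 1.** *Let $D'$ be a random subset of a fixed set $D$, with $\Pr[e\notin D']\le q$ for all $e\in D$. Then $\mathbb E f(D')\ge(1-q)f(D)$.*

*Proof.* Order $D$, and let $D_{<e}$ be the set of elements before $e$. Submodularity gives $f(D')\ge\sum_{e\in D'}f(e\mid D_{<e})$. These terms are non-negative, and their sum over all of $D$ is $f(D)$. Take expectations. ∎

**Phases and pools.** Let $H=\lceil\log_2n\rceil$ and $\ell_t=2^{H-t}$ for $0\le t\le H$. In both algorithms, the solution for time $s$ is produced by phases $1,\dots,H+1$. Phase $t$ sees the live set as it was at time $\sigma_t=\sigma_t(s)$, where
$$\sigma_t=\ell_t\big(\lfloor s/\ell_t\rfloor-2\big)\quad(0\le t\le H),\qquad \sigma_{H+1}=s .$$
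Note that $\sigma_0<0$. Phase $t$ receives its own copy of the result of phase $t-1$, together with the *pool*
$$P_t=(A_{t-1}\cap V_{\sigma_t})\cup(V_{\sigma_t}\setminus V_{\sigma_{t-1}}).$$
It *sets aside* some subset $A_t\subseteq P_t$. We put $A_0=A_{H+1}=\emptyset$.

**Lemma 2.** *The following hold for every $s$.*

*(a) For $0\le t\le H$, we have $\sigma_t+\ell_t\le\sigma_{t+1}$ and $s-\sigma_t<3\ell_t$.*

*(b) Every $e\in V_s$ belongs to $P_t\setminus A_t$ for some $t$.*

*(c) Suppose that each phase makes at most $Q\ge1$ queries per pool element, and that $|A_t|\le K\ell_t$ for $t\le H$, where $K\ge1$. Then the phases for time $s$ can be completed by the end of update $s$, with $O(HKQ)$ queries in every update. The input of each execution of a phase is fixed when the execution starts.*

*Proof.* (a) For $t<H$,
$$\sigma_t+\ell_t=\ell_t\lfloor s/\ell_t\rfloor-2\ell_{t+1}\le\ell_{t+1}\lfloor s/\ell_{t+1}\rfloor-2\ell_{t+1}=\sigma_{t+1}.$$
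Also $\sigma_H+\ell_H=s-1$. The second inequality is immediate from the definition.

(b) The element $e$ is in $P_t$ for the first $t$ with $e\in V_{\sigma_t}$. It stays live until time $s$, so whenever it is set aside it enters the next pool. Take the last pool that contains it.

(c) For $t\le H$, the value of $\sigma_t$ determines $\sigma_0,\dots,\sigma_{t-1}$. Hence one execution of phase $t$ serves all times $s$ with the same $\sigma_t$. If $\sigma_t\le0$, the pool is empty and no queries are needed. Otherwise, spread the execution over updates $\sigma_t+1,\dots,\sigma_t+\ell_t$. By (a), the execution of phase $t-1$ that it needs has already finished.

The values of $\sigma_t$ are multiples of $\ell_t$, so only one execution of phase $t$ runs at a time. By (a), $|P_t|\le(K+3)\ell_{t-1}=2(K+3)\ell_t$, so it needs $O(KQ)$ queries per update. Phase $H+1$ has at most $K+3$ pool elements and runs during update $s$. ∎

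## 3 Cardinality Constraints

In this section the feasible sets are those with at most $k$ elements. Fix $\varepsilon\le1/20$. Our algorithm, Fractional-Pruning, has one *instance* for each target $G$ that is an integer power of $1+\varepsilon$. The instance receives the updates of those elements $e$ with $G/k\le f(e)<G$. It is created when it first receives an update, and it follows the schedule of Section 2 counting only its own updates.

The instance works with the function $g=\min\{f,2G\}$ and the parameters
$$J=\lceil\log_2k\rceil,\qquad \theta_j=2^{J-j}\,\frac Gk\quad(0\le j\le J),\qquad q=\frac{\varepsilon}{HJ},\qquad L=\Big\lceil\frac{3H}\varepsilon\Big\rceil .$$
The *share* of phase $t\le H$ is $b_t=G/(L\ell_t)$, which doubles from one phase to the next. We put $b_{H+1}=\infty$.

A fractional solution is a list $x$ of *tickets* $(e,p,\theta)$, each consisting of an element, a probability and a threshold. The random set $R(x)$ is formed by drawing each ticket independently with its probability and collecting the elements of the drawn tickets. The *credit* of a ticket is $p\theta$, and $c(x)$ is the total credit of $x$. The list is *full* if $c(x)=G$.

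The *capped marginal contribution* of $e$ is
$$m_\theta(e\mid x)=\mathbb E\,\min\{g(e\mid R(x)),\ \theta/q\}.$$
It does not increase when tickets are appended to $x$. To *test $e$ at $\theta$*, we average $N=\lceil Cq^{-1}\varepsilon^{-2}\log(n/\varepsilon)\rceil$ fresh samples of the quantity inside the expectation, where $C$ is a large constant. The element passes if the average is at least $\theta$.

> **Algorithm 1: phase $t$ of Fractional-Pruning**
>
> **Input:** the list $x$ of phase $t-1$ (empty if $t=1$) and the pool $P=P_t$.
>
> 1. Let $A\leftarrow\emptyset$.
> 2. For each *pass* $j=1,\dots,J$, and for each $e$ still in $P$:
>    - If $x$ is full, return $(x,\emptyset)$.
>    - Test $e$ at $\theta_j$. If it passes:
>      - let $p\leftarrow\min\{1,\ b_t/\theta_j,\ (G-c(x))/\theta_j\}$;
>      - append $(e,p,\theta_j)$ to $x$ and remove $e$ from $P$;
>      - if $p\theta_j=b_t$, add $e$ to $A$.
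> 3. Return $(x,A)$. The elements left in $P$ are eliminated.

Let $x$ be the list after phase $H+1$. Call a ticket *dead* if its element has been deleted, and let $x^+$ be $x$ without its dead tickets. Since $c(x)\le G$ and every threshold is at least $G/k$, the probabilities in $x^+$ sum to at most $k$.

We turn $x^+$ into a set by randomized pipage rounding [11], which needs no queries. While two probabilities are fractional, move them in opposite directions by a random amount of mean zero that makes one of them integral. Then round the last fractional probability, if there is one, on its own. By submodularity, $\mathbb E\,g(R(\cdot))$ is convex along each move. The result is therefore a set $S$ of at most $k$ live elements with
$$\mathbb E\,g(S)\ge\mathbb E\,g(R(x^+)).\tag{1}$$

After every update, let $\mu$ be the largest value of a single live element. For each target $G\in(\mu,k\mu/2]$, the algorithm rounds the list $x^+$ of that instance $\lceil C\varepsilon^{-1}\log n\rceil$ times with fresh coins. It outputs the best of these sets, or the best single element if that is better.

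**Theorem 3.** *Fractional-Pruning makes $O(\varepsilon^{-5}\log^4(n/\varepsilon)\log^3k)$ queries in every update. Against any adaptive adversary, with probability at least $1-1/n$, its output has value at least $(1/2-7\varepsilon)\mathrm{OPT}_s$ for all $s$.*

Call a test *correct* if either the element passes and $m_\theta(e\mid x)\ge(1-\varepsilon)\theta$, or it fails and $m_\theta(e\mid x)\le(1+\varepsilon)\theta$. In Lemmas 5 and 6 we fix an instance, a time, and a history in which all tests were correct. The lists $x$ and $x^+$ are then fixed, and expectations refer only to a new draw of the tickets. In particular, it does not matter how the adversary chose the deletions.

We first bound the joint value of elements that have failed tests.

**Lemma 4.** *Let $y$ be a list and let $D$ be a set with $m_\theta(e\mid y)\le(1+\varepsilon)\theta$ for all $e\in D$. Then*
$$\mathbb E\,g(D\mid R(y))\le(1+\varepsilon)\theta|D|+4qG .$$

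*Proof.* Write $R=R(y)$ and $D'=\{e\in D: g(e\mid R)\le\theta/q\}$. Markov's inequality, applied to the capped contribution, gives $\Pr[e\notin D']\le(1+\varepsilon)q\le2q$ for each $e\in D$. Moreover,
$$g(D\mid R)=g(D'\mid R)+g(D\mid R\cup D')\le\sum_{e\in D}\min\{g(e\mid R),\theta/q\}+g(D)-g(D').$$
The sum has expectation at most $(1+\varepsilon)\theta|D|$. By Lemma 1, $\mathbb E[g(D)-g(D')]\le2q\,g(D)\le4qG$. ∎

Next we bound the damage done by deletions.

**Lemma 5.** *The dead tickets have total credit at most $\varepsilon G$, and $\mathbb E\,g(R(x^+))\ge\mathbb E\,g(R(x))-7\varepsilon G$.*

*Proof.* Phase $H+1$ has no dead tickets. A phase $t\le H$ gives each element of $P_t\subseteq V_{\sigma_t}$ at most one ticket, of credit at most $b_t$. By Lemma 2(a), fewer than $3\ell_t$ of these elements have since been deleted. The dead credit is thus at most $\sum_{t\le H}3\ell_tb_t=3HG/L\le\varepsilon G$.

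Number the passes of phases $1,\dots,H$ consecutively by $i=1,\dots,HJ$, and draw all tickets of $x$. Let $R$ be the resulting set and $R^+$ its live part. Let $R_{<i}$ be the set drawn from the passes before $i$, and let $D_i$ be the set drawn from the dead tickets of pass $i$. Since $R_{<i}\subseteq R^+\cup D_1\cup\dots\cup D_{i-1}$,
$$g(R)-g(R^+)=\sum_i g(D_i\mid R^+\cup D_1\cup\dots\cup D_{i-1})\le\sum_i g(D_i\mid R_{<i}).$$

Suppose pass $i$ has threshold $\theta_j$, and let $y$ be the list at the start of this pass. Every $e$ that receives a ticket in the pass satisfies $m_{2\theta_j}(e\mid y)\le(1+\varepsilon)2\theta_j$. For $j\ge2$, this is because $e$ failed at $\theta_{j-1}=2\theta_j$ against a prefix of $y$. For $j=1$, it is because $f(e)<G\le\theta_0=2\theta_1$.

The set $D_i$ is independent of $R_{<i}$, so we may condition on $D_i$ and apply Lemma 4. This gives
$$\mathbb E\,g(D_i\mid R_{<i})\le2(1+\varepsilon)\,\theta_j\,\mathbb E|D_i|+4qG .$$
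Here $\theta_j\mathbb E|D_i|$ is exactly the dead credit of pass $i$. Summing over the passes bounds the loss by $2(1+\varepsilon)\varepsilon G+4qHJG\le7\varepsilon G$. ∎

We can now show that an instance whose target is not too high nearly attains it.

**Lemma 6.** *If $\mu<G$ and the current optimum is at least $2G$, then $\mathbb E\,g(R(x^+))\ge(1-12\varepsilon)G$.*

*Proof.* Suppose first that $x$ is full. Consider a live ticket $(e,p,\theta)$. Let $y$ be the part of $x$ before it, and let $y^+$ be the live part of $y$. Appending the ticket to $y^+$ increases the expected value by
$$p\,\mathbb E\,g(e\mid R(y^+))\ \ge\ p\,m_\theta(e\mid y)\ \ge\ (1-\varepsilon)p\theta .$$
By Lemma 5 the live tickets have credit at least $(1-\varepsilon)G$. Hence $\mathbb E\,g(R(x^+))\ge(1-\varepsilon)^2G$.

Now suppose that $x$ is not full. Then no phase returned early, and every ticket has $p=\min\{1,b_t/\theta_j\}$. Let $O$ be an optimal solution and let $\tau=\theta_J=G/k$. We claim that $m_\tau(o\mid x)\le(1+\varepsilon)\tau$ for every $o\in O$.

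The claim is clear if $f(o)<\tau$. Otherwise $o$ belongs to the instance, because $f(o)\le\mu<G$. By Lemma 2(b), some phase had $o$ in its pool and did not set it aside. In that phase, $o$ either failed the test at $\tau$ against a prefix of $x$, or received a ticket with $p=1$. In the first case the claim follows from the correctness of the test. In the second case $o$ always belongs to $R(x)$, so its marginal contribution is zero.

Lemma 4 now gives
$$2G=g(O)\le\mathbb E\,g(R(x))+\mathbb E\,g(O\mid R(x))\le\mathbb E\,g(R(x))+(1+\varepsilon)G+4qG .$$
Thus $\mathbb E\,g(R(x))\ge(1-5\varepsilon)G$, and Lemma 5 completes the proof. ∎

*Proof of Theorem 3.* We begin with the query bound. Every element set aside in phase $t$ adds credit $b_t$, so $|A_t|\le G/b_t=L\ell_t$ whatever the outcomes of the tests. A pool element costs at most $2JN$ queries. By Lemma 2(c), an instance makes $O(HLJN)$ queries for each update it receives. An update reaches $O(J/\varepsilon)$ instances, for a total of $O(\varepsilon^{-5}H^3J^3\log(n/\varepsilon))$ queries. Evaluating the rounded sets adds only $O(\varepsilon^{-2}J\log n)$.

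When a test starts, its element, threshold and list are fixed, and later updates do not change them. Its samples are fresh and lie in $[0,\theta/q]$. By the Chernoff bound, the test is incorrect with probability at most $\exp(-\varepsilon^2qN/3)$, conditionally on the history before it. There are $\mathrm{poly}(n/\varepsilon)$ tests in total. For large $C$, all of them are correct with probability at least $1-1/(2n)$.

Consider a time $s$ at which all tests so far were correct and $\mathrm{OPT}_s>0$. Let $G$ be the largest target with $2G\le\mathrm{OPT}_s$. If $G\le\mu$, the best single element has value at least $G$. Otherwise $G\in(\mu,k\mu/2]$, because $\mathrm{OPT}_s\le k\mu$. By Lemma 6 and (1), each rounded set $S$ of this instance has $\mathbb E\,g(S)\ge(1-12\varepsilon)G$. Since $g\le2G$,
$$\Pr[g(S)\ge(1-13\varepsilon)G]\ge\varepsilon/2 .$$
The rounding coins are tossed after update $s$ is chosen, so all repetitions fail with probability at most $1/(2n^2)$.

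By a union bound, with probability at least $1-1/n$, every output has value at least
$$\frac{1-13\varepsilon}{2(1+\varepsilon)}\,\mathrm{OPT}_s\ge\Big(\frac12-7\varepsilon\Big)\mathrm{OPT}_s .\qquad∎$$

## 4 Matroid Constraints

In this section the feasible sets are the independent sets of a matroid of rank $k$. We discard loops on arrival. The phases are as before, but the fractional solution is now the uniform distribution over many copies of a streaming algorithm. An element enters at most one copy in each phase. The number of copies halves from one phase to the next, so the share of an element again doubles.

There is one instance for each integer power $G$ of two. It receives the updates of those $e$ with $\varepsilon G/k\le f(e)\le G$, and it counts only its own updates.

A *copy* stores the set $Z$ of elements it has *taken*, their weights, and an independent set $S\subseteq Z$. Both sets are initially empty. When an element $e$ is offered, the copy computes $w(e)=f(e\mid Z)$ and applies the following version of the swapping rule of [12].

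- If $w(e)<\varepsilon G/k$, it ignores $e$.
- Otherwise, if $S+e$ is independent, it takes $e$ and adds it to $S$.
- Otherwise, let $u\ne e$ be a lightest element on the circuit of $S+e$. If $w(e)\ge2w(u)$, it takes $e$ and replaces $u$ by $e$ in $S$. If not, it ignores $e$.

Ignoring an element leaves the copy unchanged. An offer costs $O(\log k)$ queries, since $u$ can be found by binary search over the prefixes of $S$ in decreasing order of weight.

Let $L=\lceil CH^2\varepsilon^{-2}\log(n/\varepsilon)\rceil$ and $r=\lceil C\varepsilon^{-1}\log(n/\varepsilon)\rceil$ for a large constant $C$. Phase 1 receives $L\ell_0$ empty copies.

> **Algorithm 2: phase $t\le H$ of Ensemble-Pruning**
>
> **Input:** the $L\ell_{t-1}$ copies of phase $t-1$ and the pool $P_t$.
>
> 1. Keep a uniformly random half of the copies.
> 2. For each $e\in P_t$, draw $r$ of the kept copies independently and uniformly.
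>    - If one of them would take $e$, offer $e$ to the first such copy and set $e$ aside.
>    - Otherwise eliminate $e$.

Phase $H+1$ offers every element of its pool to each of the $L$ remaining copies. After every update, the algorithm consults the instance with $\mu\le G<2\mu$, where $\mu$ is again the largest value of a single live element. It outputs the best set $S\cap V_s$ among the final copies of that instance. If $\mu=0$, it outputs the empty set.

**Theorem 7.** *Ensemble-Pruning makes $k\cdot\mathrm{poly}(\log n,1/\varepsilon)$ queries in every update. Against any adaptive adversary, with probability at least $1-1/n$, its output has value at least $(1-6\varepsilon)\mathrm{OPT}_s/4$ for all $s$.*

The analysis of a single copy is standard, and we include it for completeness.

**Lemma 8.** *A copy takes at most $M=k(1+\log_2(k/\varepsilon))$ elements. If $O$ is independent, and each $o\in O$ was offered to the copy or has $f(o)<\varepsilon G/k$, then $f(O)\le4f(S)+\varepsilon G$.*

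*Proof.* The taken elements form at most $k$ chains of replacements. Along a chain the weights at least double, and they lie in $[\varepsilon G/k,G]$. This proves the first claim.

We have $f(Z)=w(Z)$, and submodularity gives $f(S)\ge w(S)$. Each replacement raises $w(S)$ by at least the weight that is removed, so $w(Z)\le2w(S)$.

For $\theta>0$, let $S_\theta$ be the set of elements of $S$ with weight at least $\theta$. The span of $S_\theta$ never shrinks, because a replaced element is spanned by the rest of its circuit, and these elements are at least as heavy.

Let $O'$ be the set of elements of $O\setminus Z$ that were ignored in the third case of the rule. For $o\in O'$, let $w(o)$ be its weight at one such offer. Then $o$ is spanned by $S_{w(o)/2}$ at that moment, and hence at the end. As $O'$ is independent, $|\{o\in O':w(o)\ge2\theta\}|\le|S_\theta|$ for all $\theta>0$. Integrating over $\theta$ gives $w(O')\le2w(S)$.

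Every other $o\in O\setminus Z$ has $f(o\mid Z)<\varepsilon G/k$. Therefore $f(O)\le f(Z)+w(O')+\varepsilon G\le4f(S)+\varepsilon G$. ∎

A copy *misses* an eliminated element if it would have taken that element at the moment of elimination. A final copy is *spoiled* if it has taken an element that is no longer live.

**Lemma 9.** *With probability at least $1-1/n$, the following hold in all instances at all times. Each eliminated element is missed by at most a $2\varepsilon$ fraction of the final copies, and at most a $2\varepsilon$ fraction of the final copies are spoiled.*

*Proof.* If more than an $\varepsilon$ fraction of the current copies would take an element, it is eliminated with probability at most $(1-\varepsilon)^r$.

Next consider a set of copies that is determined before a halving step. By Hoeffding's inequality for sampling without replacement, the step increases the fraction of copies in this set by more than $\varepsilon/H$ with probability at most $\exp(-2L\varepsilon^2/H^2)$. In each execution of phase $t$, we apply this bound to the following sets:

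- for each element eliminated in an earlier phase, the copies that miss it;
- the copies that have taken an element outside $V_{\sigma_t}$.

All these sets are determined when the execution starts. There are $\mathrm{poly}(n/\varepsilon)$ bad events in total, so for large $C$ none occurs with probability at least $1-1/n$. Since there are $H$ halving steps, the first claim follows.

For the second claim, let $\kappa_t$ be the fraction of copies at the end of phase $t$ that have taken an element outside $V_{\sigma_t}$. Thus $\kappa_0=0$. Phase $t$ receives $L\ell_{t-1}$ copies. Any one element has been taken by at most $H$ of them, since it enters at most one copy in each earlier phase. By Lemma 2(a), fewer than $3\ell_{t-1}$ deletions occur between $\sigma_{t-1}$ and $\sigma_t$. These deletions add at most $3H/L\le\varepsilon/(H+1)$ to the fraction.

For $t\le H$, halving adds at most $\varepsilon/H$. The offers of phase $t$ add nothing, because $P_t\subseteq V_{\sigma_t}$. Summing over the phases gives $\kappa_{H+1}\le2\varepsilon$. ∎

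*Proof of Theorem 7.* By Lemma 8, $|A_t|\le ML\ell_t$. A pool element costs $O((r+L)\log k)$ queries, and an update reaches $O(\log(k/\varepsilon))$ instances. Choosing the output costs $L$ more queries. Lemma 2(c) now gives the query bound.

Assume the event of Lemma 9, let $O$ be optimal at time $s$, and consider the instance that is consulted. For a final copy $a$, let $O_a$ be $O$ without the eliminated elements that $a$ misses. By Lemma 2(b), each $o\in O_a$ has $f(o)<\varepsilon G/k$, or was offered in phase $H+1$, or was eliminated at a moment when $a$ would have ignored it. In the last case, we may insert an offer of $o$ into the history of $a$ at that moment without changing anything. Lemma 8 therefore shows that the solution $S_a$ of this copy satisfies $4f(S_a)\ge f(O_a)-\varepsilon G$.

By Lemma 1, the average of $f(O_a)$ over the final copies is at least $(1-2\varepsilon)f(O)$. Spoiled copies contribute at most $2\varepsilon f(O)$ to this average. Hence some unspoiled copy has $f(O_a)\ge(1-4\varepsilon)f(O)$. Its solution consists of live elements. Since $G<2\mu\le2f(O)$, this solution has value at least $(1-6\varepsilon)f(O)/4$. ∎

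## 5 Deterministic Algorithms

The algorithms above keep no secrets, but they do toss fresh coins. We now show that this is unavoidable, already for a cardinality constraint. The lower bound allows queries to arbitrary sets, including sets with deleted elements.

**Theorem 10.** *For every $k\ge2$ and $\eta\in(0,1]$ there is $\delta>0$ such that the following holds for all sufficiently large $n$. Suppose a deterministic algorithm makes at most $n^{1+\delta}$ queries in total on every input with at most $n$ updates. Then on some input, at some time $s$, we have $\mathrm{OPT}_s=k$ while the output has value at most $1+\eta$.*

We first construct a function that rewards sets whose points are far apart. The number of clusters at one distance scale need not be submodular. On any small set, however, it is submodular at almost all scales, and a small concave term repairs the rest.

**Lemma 11.** *Let $z=\lceil2k^2/\eta\rceil$ and $D=2^{z^5}$. For every finite graph $\Gamma$ there is a monotone submodular function $f_\Gamma\le k$ on its vertices, with $f_\Gamma(\emptyset)=0$, such that:*

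*(a) $f_\Gamma(X)=k$ if $|X|\ge z$, and otherwise $f_\Gamma(X)$ depends only on the pairwise distances in $\Gamma$ between the vertices of $X$;*

*(b) $f_\Gamma(X)\le1+\eta$ if $X$ is a clique with at most $k$ vertices;*

*(c) $f_\Gamma(X)=k$ if $X$ consists of $k$ vertices at pairwise distance greater than $D$.*

*Proof.* Distances may be infinite. For $0\le i<z^5$, join two vertices of $X$ if their distance is at most $2^i$, and let $c_i(X)$ be the number of components of the resulting graph on $X$. Put
$$u(X)=z^{-5}\sum_ic_i(X),\qquad \beta=k/z^2,\qquad h(y)=\beta y(2z-y).$$
Define $f_\Gamma(X)=\min\{k,\ u(X)+h(|X|)\}$ for $|X|\le z$, and $f_\Gamma(X)=k$ for $|X|>z$. Since $h(z)=k$, property (a) holds. In (b) we have $u(X)\le1$ and $h(|X|)\le2k^2/z\le\eta$. In (c) we have $u(X)=k$.

It remains to prove monotonicity and submodularity. Fix $Y$ with $|Y|\le z$. Call the scale $i$ *clean* if no pair in $Y$ has distance in $(2^i,2^{i+1}]$. At a clean scale, the triangle inequality shows that being within distance $2^i$ is an equivalence relation on $Y$. For $X\subseteq Y$, the value $c_i(X)$ is then the number of classes that $X$ meets, which is a monotone submodular function of $X$.

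Each pair in $Y$ makes at most one scale unclean, so at most $z^2$ scales are unclean. Their total contribution to $u(X)$ lies between $0$ and $z^3/z^5\le\beta$. Thus, on subsets of $Y$, and for distinct $a,b\notin X$,
$$u(X+a)-u(X)\ge-\beta,\qquad u(X+a)+u(X+b)-u(X+a+b)-u(X)\ge-2\beta .$$
For the function $h(|X|)$, the first expression is at least $\beta$ and the second equals $2\beta$. Hence $u+h$ is monotone submodular on the subsets of $Y$, and so is $f_\Gamma$.

This verifies both local inequalities whenever the largest set involved has at most $z$ elements. If $|X+a|>z$, monotonicity follows from $f_\Gamma\le k$. If $|X+a+b|>z$, the submodular inequality reads $2k\ge k+f_\Gamma(X)$, which also holds. ∎

*Proof of Theorem 10.* Let $\delta=1/(2D+2)$ and $\Delta=\lceil8z^2n^\delta\rceil$. The universe is the vertex set of a graph $\Gamma$ with $\lfloor n/2\rfloor$ vertices and initially no edges. Following [8], call a vertex *open* while its degree is less than $\Delta$, and *closed* afterwards. Let $\Gamma^*$ be $\Gamma$ together with all edges between open vertices. We only ever add edges between open vertices, so $\Gamma$ can only gain edges and $\Gamma^*$ can only lose them.

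To *fix* the distance between two vertices, take a shortest path between them in $\Gamma^*$, if there is one, and add its missing edges to $\Gamma$. The open vertices form a clique in $\Gamma^*$, so the path has at most two open vertices, and at most one edge is added. Every later version of $\Gamma$ contains this path and is contained in the present $\Gamma^*$. The distance in $\Gamma$ therefore never changes again. If there was no path, it stays infinite.

We answer a query $X$ with $|X|\ge z$ by $k$. For a smaller $X$, we fix all its pairwise distances and answer $f_\Gamma(X)$. By Lemma 11(a), all answers remain consistent with $f_\Gamma$ as $\Gamma$ grows.

The update sequence first inserts every vertex. Then, as long as the output contains a closed vertex, it deletes such a vertex. At every moment the interaction so far agrees with a run on the fixed function $f_\Gamma$, so the query bound applies during the first $n$ updates. At most $z^2n^{1+\delta}/2$ edges are added, and hence at most $z^2n^{1+\delta}/\Delta\le n/8$ vertices close. The process therefore stops after at most $n/8$ deletions. At that time at least $n/4$ vertices are live, and the output $S$ consists of open vertices.

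Add all edges within $S$, which preserves all earlier answers. In the resulting graph, $f_\Gamma(S)\le1+\eta$ by Lemma 11(b). All degrees are at most $\Delta+k$, so a ball of radius $D$ has at most $(\Delta+k)^{D+1}=O_{k,\eta}(\sqrt n)$ vertices. For large $n$, we can therefore greedily choose $k$ live vertices at pairwise distance greater than $D$. By Lemma 11(c), the optimum is $k$.

Since the algorithm is deterministic, it outputs the same set $S$ when this final function and this update sequence are fixed in advance. ∎

## 6 Conclusion

For a cardinality constraint and polylogarithmically many queries per update, the best constant ratio is now determined in all three models. It is $1/2$ against an oblivious adversary, it remains $1/2$ against an adaptive adversary, and no positive constant is achievable deterministically. Pruning in phases removes the need to hide a random sample from the adversary. The coins that remain are used to estimate, subsample and round, and each may be revealed as soon as it is tossed.

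**Future directions.** Our results leave three questions open.

- Can the factor $k$ in Theorem 7 be removed, as it was for oblivious adversaries in [6]?
- Our output may change completely after an update, and our work outside the oracle is not polylogarithmic. Can Theorem 3 be achieved with polylogarithmic running time and few changes to the solution?
- Which ratios can deterministic algorithms achieve with $n^{\delta}$ queries per update, for a fixed $\delta>0$?
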